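\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\QI}{\mathrm{QI}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\arccosh}{arccosh}

\title[Counting quasi-isometry classes]{Counting quasi-isometry classes of closed negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
All closed hyperbolic manifolds of a given dimension have quasi-isometric fundamental groups. We show that the situation is the opposite once the curvature may vary in a suitable fixed compact interval of negative numbers: in every dimension at least four, the closed manifolds of volume at most $v$ then form about $v^v$ quasi-isometry classes. This is also the growth type of the number of homotopy types. Our examples are branched covers of hyperbolic manifolds assembled along finite graphs, and we use $\ell^p$-cohomology to recover the graph from the sphere at infinity.
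\end{abstract}

\maketitle

\section{Introduction}

For $n\ge 4$ the number of hyperbolic $n$-manifolds of volume at most $v$ lies between $v^{av}$ and $v^{bv}$, for some constants $a,b>0$ and all large $v$. This was proved by Burger, Gelander, Lubotzky and Mozes \cite{BGLM}. Gelander and Levit \cite{GL} showed that the lower bound survives when commensurable manifolds are identified. The upper bound, in turn, survives in variable curvature, by work of Bader, Gelander and Sauer \cite{BGS}:

\begin{thm}\label{thm:BGS}
Let $n\ge4$. There is $b=b(n)$ such that, for large $v$, the complete $n$-manifolds with sectional curvature $-1\le K<0$ and volume at most $v$ have at most $v^{bv}$ homotopy types.
\end{thm}

A much coarser way to compare two manifolds is by the quasi-isometry class of the fundamental group. For non-compact hyperbolic manifolds of finite volume, Schwartz's rigidity theorem \cite{Sc} reduces this to commensurability, and Gelander and Levit deduced that there are about $v^v$ classes. That argument rests on the cusps. Closed hyperbolic $n$-manifolds form one class, and the boundary at infinity of any closed negatively curved $n$-manifold is a topological $(n-1)$-sphere.

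Given $0<\lambda\le1$, let $\QI_{n,\lambda}(v)$ be the number of quasi-isometry classes of fundamental groups of closed Riemannian $n$-manifolds with
$$
 -1\le K\le-\lambda\qquad\text{and}\qquad \vol\le v.
$$
The examples of Gromov and Thurston \cite{GT}, combined with Tukia's theorem \cite{Tu}, show that for $n\ge4$ and $\lambda<1$ this number is eventually larger than one. The usual tool for distinguishing further classes is Pansu's conformal dimension \cite{Pa}; see \cite{Kl} for a survey. It can be made large by putting thick hyperbolic buildings inside the universal cover, but it is at most $(n-1)/\sqrt\lambda$, so this produces infinitely many classes only as $\lambda\to0$. We know of no earlier proof that $\QI_{n,\lambda}$ is unbounded for a fixed pair $(n,\lambda)$.

We show that it grows as fast as Theorem \ref{thm:BGS} allows:

\begin{thm}\label{thm:main}
For every $n\ge4$ there are constants $\lambda,a>0$ such that
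$$
 \QI_{n,\lambda}(v)\ge v^{av}
$$
for all large $v$.
\end{thm}

\begin{cor}\label{cor:growth}
Let $n\ge 4$. The number of quasi-isometry classes of fundamental groups of closed $n$-manifolds with $-1\le K<0$ and volume at most $v$ lies between $v^{av}$ and $v^{bv}$ for all large $v$. The same is true of $\QI_{n,\lambda}(v)$ for every sufficiently small $\lambda>0$.
\end{cor}

The count comes from a family in which the quasi-isometry problem can be solved completely.

\begin{thm}\label{thm:family}
Let $n\ge4$ and let $F$ be the free group of rank three. There are constants $\lambda,C>0$, and a closed Riemannian $n$-manifold $Y_H$ for every finite index subgroup $H\le F$, such that:
\begin{enumerate}
\item $Y_H$ is a branched cover of a closed hyperbolic manifold;
\item $Y_H$ has curvature $-1\le K\le-\lambda$ and volume at most $C\,[F:H]$;
\item $\pi_1(Y_H)$ is quasi-isometric to $\pi_1(Y_{H'})$ only if $H=H'$.
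\end{enumerate}
\end{thm}

\begin{rem}
The restriction on $n$ is necessary. In dimensions two and three every closed negatively curved manifold admits a hyperbolic metric, by uniformization and geometrization, so there is a single class.
\end{rem}

\begin{rem}
Our constant $\lambda$ is small and depends on $n$; we do not obtain curvature arbitrarily close to $-1$. We also do not prove that the groups $\pi_1(Y_H)$ are quasi-isometrically rigid. What we prove is that quasi-isometries preserve a certain two-dimensional part of the universal cover.
\end{rem}

{\bf Ideas and their sources:}
We keep the plan of \cite{GL}: glue pieces along a finite graph with one marked vertex, recover the graph from the result, and count subgroups of a free group. In \cite{GL} the pieces are recognized by arithmetic invariants, which quasi-isometries of closed manifolds do not see. We replace them by \emph{markers}. A totally geodesic surface, tiled by right-angled hexagons, runs through our hyperbolic manifold along the graph. We branch in the manner of Gromov and Thurston over codimension two submanifolds that pass through the edges of the hexagons. Each hexagon then unfolds to one of Bourdon's hyperbolic buildings \cite{Bo2}.

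The difficulty is to find the markers again. Their limit sets are curves in a sphere of dimension at least three, and they do not separate it. We use the equivalence relation that $\ell^p$-cohomology induces on the boundary, as studied by Bourdon and Kleiner \cite{BK}. If the branching orders are large, boundary functions of finite $p$-energy are constant on every marker. If the markers are far apart, such functions separate everything else. The point is that the exponent needed for the second statement, $p=2n+1$, does not depend on the branching orders. The idea of building functions that are constant on well separated limit sets is taken from \cite{BK}, although we give our own proof. Once a marker is located we read off the graph from its cut pairs, as in Bowditch's work \cite{Bow}, and from a comparison of colored trees like that of Behrstock and Neumann \cite{BN}.

\section{A combinatorial prelude}

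\subsection{Marked graphs and trees}
Let $K_4$ be the complete graph on $\{1,2,3,4\}$. Its edges split into three perfect matchings, which we \emph{label} $1,2,3$. We identify $F$ with $\pi_1(K_4,1)$. For a finite index subgroup $H\le F$ let $\Delta_H$ be the corresponding pointed cover of $K_4$. Each vertex of $\Delta_H$ lies on one edge of each label. We give the base vertex \emph{type} $5$, and the type of any other vertex is its image in $K_4$.

\begin{definition}
A \emph{tree over} $\Delta_H$ is a tree $T$ with a map of graphs $T\to\Delta_H$ that sends the neighbors of each vertex onto the neighbors of its image. Vertices of $T$ inherit their types from $\Delta_H$.
\end{definition}

The map is not required to be locally injective; our trees will have infinite valence.

\begin{prop}\label{prop:trees}
If a tree over $\Delta_H$ is isomorphic to a tree over $\Delta_{H'}$ by a type preserving isomorphism, then $H=H'$.
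\end{prop}

\begin{proof}
Represent $h\in H$ by a closed walk in $\Delta_H$ at the base vertex. Lift it to the first tree, carry it to the second and project it to $\Delta_{H'}$. The new walk has the same sequence of types. It therefore begins and ends at the base vertex, and it has the same image in $K_4$. Thus $h\in H'$, and the reverse inclusion follows by symmetry.
\end{proof}

\subsection{Boundary functions}
Let $X$ be a proper geodesic Gromov hyperbolic space with a proper cocompact isometric group action. A \emph{net} is a maximal $1$-separated subset $\mathcal N\subset X$. Two of its points are \emph{neighbors} if they are at distance at most $3$.

\begin{definition}
For $p\ge1$, $A_p(X)$ is the space of continuous functions $u:\partial X\to\RR$ for which there is $f:\mathcal N\to\RR$ with
$$
 \lim_{x\to\xi}f(x)=u(\xi)\quad\text{for all }\xi\in\partial X,\qquad
 \sum_{x,y\text{ neighbors}}|f(x)-f(y)|^p<\infty .
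$$
We write $\xi\sim_p\eta$ if $u(\xi)=u(\eta)$ for all $u\in A_p(X)$. We call $A_p(X)$ \emph{trivial} if it consists of constants.
\end{definition}

A quasi-isometric embedding $X'\to X$ pulls $A_p(X)$ back into $A_p(X')$. In particular $A_p$ and $\sim_p$ are preserved by quasi-isometries, and they make sense for hyperbolic groups. For a non-elementary hyperbolic group $A_p$ is non-trivial once $p$ is large, since it then contains the Lipschitz functions of a visual metric. See \cite{BP2,BK}.

We need one family of examples. The following combines results of Bourdon \cite{Bo2} and Bourdon--Pajot \cite{BP1,BP2}; for the topology of the boundary see also \cite{DO}.

\begin{thm}\label{thm:Bourdon}
Let $k\ge5$ and $m\ge3$. The graph product of copies of $\ZZ/m$ over a cycle of length $k$ is a hyperbolic group whose boundary is a Menger curve. Its space $A_p$ is trivial whenever
$$
 p<1+\frac{\log(m-1)}{\arccosh((k-2)/2)} .
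$$
\end{thm}

\subsection{A pattern of hexagons}\label{sec:pattern}
Tile a hyperbolic plane $\Pi$ by the reflections of a right-angled hexagon, whose shape will be fixed in \S\ref{sec:arith}. The edges make up complete geodesics, which we call \emph{lines}. Two lines either cross orthogonally or are at a distance bounded away from zero. Coloring the sides of the hexagon alternately by $1$ and $2$ gives each line a \emph{color}, and crossing lines have different colors.

Let $\Omega$ be the union of the thirteen tiles that meet a fixed central tile. It is convex, and consists of the center, six \emph{petals} sharing an edge with the center, and six \emph{corners}. The edges of these tiles lie on $36$ lines. Every petal has three consecutive edges in $\partial\Omega$.

Choose three pairwise disjoint petals. In the $j$-th one, the middle of these three edges is called the \emph{gate} $g_j$, and the lines of the other two edges are called \emph{thin}. Apart from the three gate lines and the six thin lines there remain $27$ lines, which we call \emph{thick}. The ten tiles other than the chosen petals are \emph{ordinary}. By inspection:
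\begin{itemize}
\item[(P1)] Among the $36$ lines, the line of $g_j$ is crossed only by the two thin lines through the ends of $g_j$.
\item[(P2)] An ordinary tile has at most one edge on a thin line. Every thin or thick line carries an edge of an ordinary tile. Any two ordinary tiles are joined by a chain of ordinary tiles in which consecutive ones share an edge.
\end{itemize}

For $m\ge3$ let $\Lambda_m$ be the group with a generator $s_\ell$ of order $m$ for each thick line and of order $2$ for each thin line, two generators commuting when their lines meet in $\Omega$. There are no rectangles in $\Pi$, so this graph product is hyperbolic \cite{Me}.

\begin{lemma}\label{lem:Lambda}
The complement of any two points in $\partial\Lambda_m$ is connected. The space $A_p(\Lambda_m)$ is trivial for $p<1+\log(m-1)/\arccosh 3$.
\end{lemma}

\begin{proof}
For an ordinary tile $\tau$, let $\Lambda_\tau$ be generated by the $s_\ell$ for its six sides. This is a retract of $\Lambda_m$, hence quasiconvex. If all the sides are thick, it is the group of Theorem \ref{thm:Bourdon} with $k=6$. If one is thin, it contains the group with $k=8$ as a subgroup of index two.

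If $\tau$ and $\tau'$ share an edge, then $\Lambda_\tau\cap\Lambda_{\tau'}$ contains the free product of the cyclic groups of the two lines through the ends of that edge. At most one of these lines is thin, so $\partial\Lambda_\tau\cap\partial\Lambda_{\tau'}$ is infinite. By (P2) the groups $\Lambda_\tau$ generate $\Lambda_m$, and any two of the Menger curves $\gamma\,\partial\Lambda_\tau$, $\gamma\in\Lambda_m$, are joined by a finite chain of such curves in which consecutive ones have infinite intersection. The union of these curves is dense in $\partial\Lambda_m$. Both claims follow, since two points do not disconnect a Menger curve and a function in $A_p(\Lambda_m)$ is constant on each of the curves.
\end{proof}

From now on $n\ge4$ is fixed and
$$
 p=2n+1.
$$
We also fix integers $3\le m_1<\dots<m_5$ such that
\begin{equation}\label{eq:orders}
 \text{each $A_p(\Lambda_{m_t})$ is trivial, and no two $\Lambda_{m_t}$ are quasi-isometric.}
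\end{equation}
To find them, start with a large $m_1$. Given $m_t$, choose $p_t$ with $A_{p_t}(\Lambda_{m_t})$ non-trivial, and use Lemma \ref{lem:Lambda} to choose $m_{t+1}$ so that $A_{p_t}(\Lambda_m)$ is trivial for all $m\ge m_{t+1}$.

\section{Graphs of spaces}\label{sec:GoS}

View $\Pi$ as a totally geodesic plane in $\HH^n$, and fix two orthogonal hyperplanes $N_1,N_2$ containing it. This is where $n\ge4$ is needed. For a line $\ell$ of color $i$, let $H_\ell$ be the hyperplane that meets $\Pi$ orthogonally along $\ell$, and put
$$
 V_\ell=H_\ell\cap N_i .
$$
If $\ell$ crosses $\ell'$, then $H_\ell,H_{\ell'},N_1,N_2$ are mutually orthogonal. A pair of codimension two subspaces in this position will be said to \emph{cross}. Let $\cP$ consist of $N_1$, $N_2$ and the $36$ hyperplanes $H_\ell$ coming from $\Omega$. We write $G_j$ for the one along the gate $g_j$.

Choose $c\ge1$, depending only on the hexagon, such that $\operatorname{diam}\Omega\le c$ and such that a point within distance $R$ of two disjoint members of $\cP$ is within $R+c$ of every point of $\Omega$. This is possible because a segment joining two ultraparallel hyperplanes passes boundedly close to their common perpendicular.

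\medskip

{\bf The building block:} Suppose that $w\ge100c$, and that $\Gamma$ is a torsion-free cocompact lattice in $\operatorname{Isom}(\HH^n)$ with the following properties.
\begin{itemize}
\item[(B1)] The stabilizer in $\Gamma$ of each $P\in\cP$ acts cocompactly on $P$ and preserves its two sides.
\item[(B2)] If $P_i\in\cP$ and $\gamma_i\in\Gamma$ are such that the hyperplanes $\gamma_iP_i$ all meet one ball of radius $w$, then there is $\gamma\in\Gamma$ with $\gamma_iP_i=\gamma P_i$ for all $i$.
\end{itemize}
Such a lattice exists for every $w$, by Proposition \ref{prop:lattice} below.

By (B2) the members of $\cP$ lie in distinct orbits and project to embedded hypersurfaces. Two of their translates intersect only as the corresponding members of $\cP$ do, hence orthogonally. Since every member of $\cP$ meets $\Omega$, we also have
\begin{equation}\label{eq:near}
 d(\gamma'P,\gamma\Omega)\le w/2\ \Longrightarrow\ \gamma'P=\gamma P\qquad(P\in\cP,\ \gamma,\gamma'\in\Gamma).
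\end{equation}
An element preserving every member of $\cP$ has a fixed point and is trivial. It follows that distinct translates of $\Omega$ are more than $w/4$ apart.

The translates of $G_1,G_2,G_3$ are pairwise disjoint. Let $\tilde Z$ be the closure of the complementary region that contains the interior of $\Omega$, and let $Z=\Stab_\Gamma(\tilde Z)\backslash\tilde Z$. This is a compact manifold with totally geodesic boundary $\partial_1Z\sqcup\partial_2Z\sqcup\partial_3Z$, where $\partial_jZ$ comes from the translates of $G_j$.

\begin{definition}\label{def:M}
Let $M_H$ be the closed hyperbolic manifold obtained by taking a copy of $Z$ for each vertex of $\Delta_H$ and, for each edge with label $j$, gluing the two corresponding copies along $\partial_jZ$ by the identity.
\end{definition}

The universal cover $\tilde M_H\cong\HH^n$ is tiled by \emph{chambers}, the images of $\tilde Z$ under the group $W$ generated by the reflections in its boundary hyperplanes. Each chamber lies over a vertex of $\Delta_H$ and so has a type.

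By (P1), a translate of $V_\ell$ misses $\partial\tilde Z$ when $\ell$ is thick, and can only meet it orthogonally when $\ell$ is thin. Hence the sets $\gamma V_\ell\cap\tilde Z$, for $\ell$ thick or thin, and their images under $W$ fit together into complete codimension two subspaces of $\tilde M_H$. We call them \emph{loci}. Two loci that meet must cross, and no three meet. A thin locus is given the order $2$. A thick locus lies in a single chamber, and is given the order $m_t$ if this chamber has type $t$.

\begin{definition}\label{def:X}
Let $\mathcal O_H$ be the orbifold with underlying space $M_H$ that is branched along the loci with these orders, the local group at a crossing being the product of the two cyclic groups. Let $X_H$ be its universal cover, with the length metric pulled back by the projection $\varpi:X_H\to\tilde M_H$.
\end{definition}

By Lemma \ref{lem:cover} below, $X_H$ is the universal cover of a closed manifold. It is a hyperbolic cone manifold whose links are joins of round spheres and circles of length at least $2\pi$. It is therefore $\mathrm{CAT}(-1)$, and its geodesics extend to rays \cite[II.5]{BH}.

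\begin{prop}\label{prop:notQI}
Suppose that $w$ is large enough in terms of $n$, $c$ and $m_5$. If $X_H$ is quasi-isometric to $X_{H'}$, then $H=H'$.
\end{prop}

The proof needs two lemmas on the geometry of $X_H$ and two on boundary functions.

A \emph{patch} is a non-empty set $\gamma\Omega\cap\tilde Z$ with $\gamma\in\Gamma$, or an image of such a set under $W$. By \eqref{eq:near} a patch is either a whole copy of $\Omega$, or a single gate seen from the side opposite to $\Omega$. A \emph{sheet} is a connected component of the union of all patches in $\tilde M_H$.

\begin{lemma}\label{lem:sheets}
\begin{enumerate}
\item Distinct sheets are more than $w/8$ apart. After applying an isometry of $\HH^n$, a sheet is either a gate or a convex union of copies of $\Omega$ in $\Pi$, and every locus within $w/8$ of it has the form $V_\ell$ for a line $\ell$ that meets it.
\item Let $R\le w/4$, and let $x$ be at distance more than $R+c$ from all sheets. Then $B(x,R)$ meets at most two loci, and if it meets two then they cross.
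\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider a patch $\gamma\Omega\cap\tilde Z$. By \eqref{eq:near} and (P1), a boundary hyperplane of $\tilde Z$ within $w/2$ of the patch is some $\gamma G_j$ and meets the patch. In the same way, a locus passing through $\tilde Z$ within $w/2$ of the patch is some $\gamma V_\ell$ and meets the patch. Distinct patches of one chamber are more than $w/4$ apart. So a sheet is obtained from a patch by repeated reflection in its gates, and has the stated form.

Now follow a geodesic of length $R\le w/8$ that starts on a patch of a sheet $\Sigma$. If it leaves the chamber, it does so through a hyperplane that meets the patch. The mirror image of the patch is then a patch of $\Sigma$ in the next chamber, at the same distance from the exit point. Inductively, the endpoint is within $R$ of a patch of $\Sigma$ in its own chamber. The remaining assertions follow from the previous paragraph.

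(2) We may assume that $x\in\tilde Z$. Consider the $\Gamma$-translates of the $36$ hyperplanes $H_\ell$ that meet $B(x,R)$. Suppose that two of them are disjoint. By (B2) and the choice of $c$, the point $x$ is within $R+c$ of every point of some $\gamma\Omega$. Either $\gamma\Omega\subset\tilde Z$, or a segment from $x$ to $\gamma\Omega$ leaves $\tilde Z$. In the second case it leaves through some $\gamma G_j$, by \eqref{eq:near}, and so $\gamma g_j\subset\tilde Z$. In both cases $x$ is too close to a patch.

Hence these hyperplanes intersect pairwise, and there are at most two of them. If none is a translate of a $G_j$, then $B(x,R)\subset\tilde Z$ and we are done. Otherwise the ball lies in the union of $\tilde Z$ and one mirror image of it, and it meets at most one locus, which is thin.
\end{proof}

A \emph{core} is a connected component of $\varpi^{-1}(\Sigma)$ for a sheet $\Sigma$. It is \emph{large} if $\Sigma$ is not a gate. A \emph{block} is a component of the preimage of one of the copies of $\Omega$ in a sheet, and a \emph{seam} is a component of the preimage of a gate in a sheet.

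\begin{lemma}\label{lem:cores}
Cores, blocks and seams are convex, and distinct cores are at least $w/8$ apart. Seams are complete geodesics, and every core that is not large is a seam. A large core is a union of blocks glued along seams in the pattern of a tree over $\Delta_H$. A block of type $t$ is quasi-isometric to $\Lambda_{m_t}$.
\end{lemma}

\begin{proof}
Let $S\subset\Pi$ be a convex union of tiles or a gate, and let $\ell$ be a line that meets $S$. The nearest point projection $y\mapsto\bar y$ from $\HH^n$ to $S$ factors through the projection to $\Pi$. That projection sends $V_\ell$ to $\ell$. As all angles in the tiling are right angles, $\ell$ projects into $\ell\cap S$. Thus $y\in V_\ell$ implies $\bar y\in V_\ell$, and every half-open segment $[y,\bar y)$ is either contained in $V_\ell$ or disjoint from it.

Suppose that all loci entering the $R$-neighborhood $U$ of $S$ are of this kind. Then the geodesic contraction of $U$ onto $S$ lifts over the complement of the loci. It does not increase lengths, so it extends to a length non-increasing deformation retraction of $\varpi^{-1}(U)$ onto $\varpi^{-1}(S)$. Consequently the components of $\varpi^{-1}(S)$ are locally convex, hence convex, and they are at least $R$ apart. We apply this with $R=w/8$ when $S$ is a sheet, using Lemma \ref{lem:sheets}, and with small $R$ when $S$ is a copy of $\Omega$ or a gate. This proves the first sentence.

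A gate meets loci only at its two ends, where the order is $2$. So a seam is a convex one-dimensional manifold without boundary, that is, a complete geodesic. In a large core a seam has a product neighborhood, with one block on each side. The core is simply connected, so its dual graph is a tree. A block lying over a vertex of $\Delta_H$ contains seams over all three gates, and they lead to blocks over the three neighbors of that vertex. Thus we have a tree over $\Delta_H$.

Finally, a block contains a homeomorphic lift of $\Omega$. Indeed, lift the central tile and then each petal across its edge. The corners are then determined, because near a crossing the preimage of $\Pi$ is a product of two stars. This lift is a strict fundamental domain for the stabilizer of the block in the deck group of $\varpi$. The stabilizer of a point is the product of the cyclic groups of the loci through it. Since the block is simply connected, its stabilizer is the direct limit of these groups \cite[II.12]{BH}, which is $\Lambda_{m_t}$.
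\end{proof}

We turn to boundary functions. For an open ball $B=B(z,r)$ we write $kB=B(z,kr)$.

\begin{lemma}\label{lem:flatten}
Let $B_i=B(z_i,r_i)$, with $r_i\le1$, be balls in a metric space of diameter at most $1$. Assume that $r_j\le r_i/100$ whenever $i\ne j$, $r_j\le r_i$ and $3B_i\cap3B_j\neq\emptyset$. Then for every $1$-Lipschitz function $f$ there is a $\frac12$-H\"older function $u$ that is constant on each $B_i$ and satisfies $\|u-f\|_\infty\le400\sup_i r_i$.
\end{lemma}

\begin{proof}
Put $\delta=1/100$, and say that $B_i$ has generation $k$ if $\delta^{k+1}<r_i\le\delta^k$. Within one generation the balls $3B_i$ are disjoint. Choose $1/r_i$-Lipschitz functions $\chi_i$ with values in $[0,1]$, equal to $1$ on $2B_i$ and to $0$ outside $3B_i$. Let $k_0$ be the first non-empty generation. Set $u_k=f$ for $k\le k_0$, and for $k\ge k_0$ put
$$
 u_{k+1}=u_k-\sum_{B_i\text{ of generation }k}\chi_i\cdot\big(u_k-u_k(z_i)\big).
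$$
If $u_k$ is $L$-Lipschitz, then each summand is $4L$-Lipschitz and bounded by $3L\delta^k$. The summands have disjoint supports, so $u_{k+1}$ is $9L$-Lipschitz. Hence for $k\ge k_0$ the function $u_k$ is $9^{k-k_0}$-Lipschitz, and the sequence converges to a function $u$ with $\|u-u_k\|_\infty\le4\cdot9^{k-k_0}\delta^k$. For $k=k_0$ this gives the required estimate. If $\delta^{k+1}<d(z,z')\le\delta^k$, then
$$
 |u(z)-u(z')|\le9\,(9\delta)^k\le90\,d(z,z')^{1/2}.
$$

Let $B_i$ have generation $k$. Then $u_{k+1}$ is constant on $2B_i$. A later ball $B_j$ does not change the value at a point $z$ unless $z\in3B_j$ and the current values at $z$ and $z_j$ differ. So generation $k+l$ reduces the radius of the ball about $z_i$ on which the function is constant by at most $3\sup r_j$, the supremum being over the balls of that generation with $3B_j\cap2B_i\ne\emptyset$. These satisfy $r_j\le\min(\delta,\delta^{l-1})r_i$. The total reduction is less than $r_i$, so $u$ is constant on $B_i$.
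\end{proof}

\begin{lemma}\label{lem:separate}
There is a universal constant $D$ with the following property. Let $X$ be a proper $\mathrm{CAT}(-1)$ space with a proper cocompact group action, in which geodesics extend to rays. Let $\mathcal C$ be a family of closed convex subsets that are pairwise at least $D$ apart. Suppose that for every $o\in X$ the number of net points $x\in B(o,R)$ for which $[o,x]$ misses all members of $\mathcal C$ is $O(e^{nR})$. If $\xi\neq\eta$ and $\xi\sim_{2n+1}\eta$, then $\xi,\eta\in\partial C$ for some $C\in\mathcal C$.
\end{lemma}

\begin{proof}
Suppose that no $\partial C$ contains both points. The open $D/2$-neighborhoods of the members of $\mathcal C$ are disjoint, so they do not cover the geodesic from $\xi$ to $\eta$. Choose $o$ on this geodesic outside all of them. Write $|x|=d(o,x)$, and equip $\partial X$ with Bourdon's metric $d_o=e^{-(\cdot|\cdot)_o}$ \cite{Bo1}. It has diameter $d_o(\xi,\eta)=1$. For each $x\in X$ choose a ray from $o$ through $x$, with endpoint $\xi_x$. There is a universal $\kappa$ such that the endpoint of any ray from $o$ passing within $3$ of $x$ is within $\kappa e^{-|x|}$ of $\xi_x$.

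For $C\in\mathcal C$ let $z_C$ be its nearest point to $o$, and put $B_C=B(\xi_{z_C},3\kappa e^{-|z_C|})$. Suppose that $C\ne C'$, $|z_C|\le|z_{C'}|$ and $3B_C\cap3B_{C'}\ne\emptyset$. Then $[o,z_{C'}]$ passes within a universal distance of $z_C$, so
$$
 D\le d(z_C,z_{C'})\le|z_{C'}|-|z_C|+\kappa'
$$
with $\kappa'$ universal. All the radii are at most $3\kappa e^{-D/2}$. Thus, if $D$ is large enough, Lemma \ref{lem:flatten} applies to the function $d_o(\xi,\cdot)$. It gives a $\frac12$-H\"older function $u$ that is constant on each $B_C$ and has $u(\xi)\ne u(\eta)$.

Define $f(x)=u(\xi_x)$ on the net. It has boundary values $u$. Let $x,y$ be neighbors. If $[o,x]$ meets some $C$, then $|x|\ge|z_C|$, and by convexity $[o,x]$ passes within $1$ of $z_C$. So both $\xi_x$ and $\xi_y$ lie in $B_C$, and $f(x)=f(y)$. For the other $x$ we have $|f(x)-f(y)|=O(e^{-|x|/2})$. By the growth assumption the $(2n+1)$-th powers of these differences are summable. Hence $u\in A_{2n+1}(X)$, which contradicts $\xi\sim_{2n+1}\eta$.
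\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:notQI}]
Write $X=X_H$ and $\rho=w/100$. We take $\rho\ge\max(D,c+9)$, and so large that
\begin{equation}\label{eq:rho}
 m_5^2\,\frac{\vol B_{\HH^n}(\rho+4)}{\vol B_{\HH^n}(1/2)}\le e^{n\rho}.
\end{equation}

\medskip
\noindent\emph{Step 1: the $\sim_p$-classes with more than two points are exactly the limit sets of the large cores.}

Let $\mathcal C$ consist of the closed $3\rho$-neighborhoods of the cores. By Lemma \ref{lem:cores} they are convex and at least $D$ apart. Let $z$ lie outside all of them. Paths lift under $\varpi$, so $\varpi(z)$ is more than $3\rho$ from every sheet. By Lemma \ref{lem:sheets}(2), the ball of radius $2\rho+8$ about $\varpi(z)$ meets at most two loci, and these cross.

If at most one locus meets the concentric ball of radius $\rho+4$, then that ball has cyclic orbifold fundamental group. If two do, then their intersection meets the larger ball, whose orbifold group is therefore a product of two cyclic groups. In either case
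$$
 \vol B_X(z,\rho+4)\le m_5^2\vol B_{\HH^n}(\rho+4).
$$
A ball of radius $1/2$ in $X$ maps onto one in $\HH^n$, so it has at least the same volume. By \eqref{eq:rho}, at most $e^{n\rho}$ net points lie within $\rho+3$ of $z$.

Now mark points at intervals of $\rho$ along a geodesic $[o,x]$ that misses $\mathcal C$, and approximate each within $1$ by a net point. Given one of these net points, there are at most $e^{n\rho}$ possibilities for the next. This verifies the growth assumption of Lemma \ref{lem:separate}. In a $\mathrm{CAT}(-1)$ space, convex sets at positive distance have disjoint limit sets. Hence every class with more than one point lies in the limit set of a single core. If the class has more than two points, this core is large.

Conversely, let $L$ be a large core and $u\in A_p(X)$. By Lemma \ref{lem:cores} and \eqref{eq:orders}, $u$ is constant on the limit set of each block of $L$. Adjacent blocks share the endpoints of a seam. The union of the limit sets of the blocks is dense in $\partial L$, because the stabilizer of $L$ in $\pi_1^{\mathrm{orb}}(\mathcal O_H)$ acts cocompactly on $L$. So $u$ is constant on $\partial L$.

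\medskip
\noindent\emph{Step 2: the topology of $\partial L$ determines the tree of blocks.}

Call $I\subset\partial L$ \emph{inseparable} if, for any two points $\alpha,\beta\in\partial L$, the set $I\setminus\{\alpha,\beta\}$ lies in one component of $\partial L\setminus\{\alpha,\beta\}$. The limit set of a block is inseparable, by Lemma \ref{lem:Lambda}.

A seam cuts $L$ into two convex halves. Their limit sets are closed, cover $\partial L$, and meet exactly in the two endpoints of the seam. Distinct seams are at positive distance, so they have no endpoint in common. It follows that the limit sets of two distinct blocks meet in two points if the blocks are adjacent, and are disjoint otherwise.

Let $I$ be infinite and inseparable. For each seam, $I$ lies in the limit set of exactly one half; orient the corresponding edge of the tree towards that half. There is no infinite directed ray, since along it the convex halves would leave every compact set and their limit sets would shrink to a point. So there is a block $B$ towards which all incident edges point. A point of $\partial L\setminus\partial B$ lies strictly beyond one of the seams of $B$, and therefore $I\subset\partial B$. Thus the limit sets of the blocks are precisely the maximal infinite inseparable subsets of $\partial L$, and adjacency of blocks is read from their intersections.

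\medskip
\noindent\emph{Step 3: conclusion.}

Let $\phi:X_H\to X_{H'}$ be a quasi-isometry. By Step 1 its boundary map takes the limit set of a large core $L$ onto that of a large core $L'$. By Step 2 it induces an isomorphism between their trees of blocks. A block lies within bounded distance of the union of the geodesics joining its limit points, so $\phi$ takes each block to within finite Hausdorff distance of the corresponding block. Corresponding blocks are therefore quasi-isometric, and by \eqref{eq:orders} they have the same type. Proposition \ref{prop:trees} gives $H=H'$.
\end{proof}

\section{Constructing the building block}

Two things remain to be supplied: a lattice satisfying (B1) and (B2), and smooth negatively curved manifolds covering the orbifolds $\mathcal O_H$.

\subsection{An arithmetic manifold with sparse hypersurfaces}\label{sec:arith}
Let $k=\QQ(\sqrt2)$, and model $\HH^n$ on the form
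$$
 q=-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2 .
$$
Take $\Pi=\{x_3=\dots=x_n=0\}$, $N_1=\{x_3=0\}$ and $N_2=\{x_4=0\}$. Geodesics defined over $k$ are dense among the geodesics of $\Pi$. Choose three that are pairwise ultraparallel and bound a common region. Their common perpendiculars are defined over $k$ as well, and the six geodesics bound a right-angled hexagon. This is the hexagon we use in \S\ref{sec:pattern}. All members of $\cP$ are then defined over $k$.

We use the following theorem of Haglund and Wise \cite[Theorem 4.25]{HW}, in the form given by Shepherd \cite{Sh}.

\begin{thm}\label{thm:connected}
Let $(Q_i,q_i)\to(Q,q_0)$ be finitely many based local isometries of finite virtually special cube complexes. There is a based finite cover of $Q$ in which the based elevations of the $Q_i$ are embedded, and in which the intersection of any non-empty collection of these elevations is connected.
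\end{thm}

\begin{prop}\label{prop:lattice}
For every $w$ there is a lattice $\Gamma$ satisfying \textup{(B1)} and \textup{(B2)}.
\end{prop}

\begin{proof}
The integral isometries of $q$ form a cocompact lattice, and the stabilizer in it of a hyperplane defined over $k$ acts cocompactly on that hyperplane. In a deep enough congruence subgroup there is no torsion, and no element sends a normal vector of a member of $\cP$ to its negative. By Bergeron, Haglund and Wise \cite{BHW}, a further finite index subgroup $\Gamma_0$ is the fundamental group of a finite special cube complex $Q$. Property (B1) holds for $\Gamma_0$ and its finite index subgroups.

Let $\psi$ be a $\Gamma_0$-equivariant map from $\HH^n$ to the vertices of the universal cover $\tilde Q$, taking bounded sets to finite sets. For $P\in\cP$ the group $\Stab_{\Gamma_0}(P)$ is quasiconvex. By \cite{Ha} it acts cocompactly on a convex subcomplex $\tilde Q_P$, which we may take to contain a fixed base vertex and the image under $\psi$ of the closed $w$-neighborhood of $P$. Apply Theorem \ref{thm:connected} to the maps $\Stab_{\Gamma_0}(P)\backslash\tilde Q_P\to Q$, and let $\Gamma\le\Gamma_0$ be the group of the resulting cover. Since the elevations are embedded, an element $\gamma\in\Gamma$ with $\gamma\tilde Q_P\cap\tilde Q_P\neq\emptyset$ preserves $P$.

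Suppose that the hyperplanes $\gamma_iP_i$ meet a ball of radius $w$ with center $x$. Then $\psi(x)\in\bigcap_i\gamma_i\tilde Q_{P_i}$. The image of $\psi(x)$ in $\Gamma\backslash\tilde Q$ is joined to the base point by a path in the intersection of the elevations. Lifting this path from the base vertex, we find $\gamma\in\Gamma$ with $\gamma^{-1}\psi(x)\in\bigcap_i\tilde Q_{P_i}$. So $\gamma^{-1}\gamma_i$ preserves $P_i$ for every $i$, which is (B2).
\end{proof}

\subsection{From orbifolds to Riemannian manifolds}

\begin{lemma}\label{lem:cover}
The orbifold $\mathcal O_H$ is covered by a closed manifold $Y_H$, with degree bounded independently of $H$.
\end{lemma}

\begin{proof}
Each $N_i$, and each $H_\ell$ with $\ell$ thick or thin, gives a co-oriented embedded hypersurface in $Z$ that is disjoint from the boundary or orthogonal to it. Its copies form a closed co-oriented hypersurface in $M_H$. When $\ell$ is thick we split this hypersurface into five parts, according to the types of the pieces. In this way the branching set of $\mathcal O_H$ is written as a union of $6+27\cdot5$ sets of the form $S\cap S'$. Here $S,S'$ are transverse co-oriented closed hypersurfaces, possibly empty or disconnected, and the order $m$ is constant on $S\cap S'$.

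Collapsing the complements of collars of $S$ and $S'$ defines a map from $M_H$ to the two-torus, for which $S\cap S'$ is the preimage of a regular value. We obtain a homomorphism from $\pi_1(M_H\setminus(S\cap S'))$ to the free fundamental group of the punctured torus. It sends each meridian to a conjugate of the commutator of the generators, or of its inverse. Map the free group onto the Heisenberg group over $\ZZ/m$, in which this commutator has order $m$.

The product of these homomorphisms is defined on the fundamental group of the complement of the branching set. A meridian has the prescribed order in its own factor and is trivial in all the others. So the product descends to $\pi_1^{\mathrm{orb}}(\mathcal O_H)$ and is injective on the local groups. Its kernel defines $Y_H$, and the target group does not depend on $H$.
\end{proof}

The next lemma adapts the smoothing of Gromov and Thurston \cite{GT} to crossing loci; compare \cite{FS}.

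\begin{lemma}\label{lem:smooth}
There are constants $\lambda_1,\lambda_2,C_0>0$, independent of $H$, such that $Y_H$ has a smooth metric with $-\lambda_1\le K\le-\lambda_2$ and volume at most $C_0$ times the volume of its cone metric.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sheets} there is $\varepsilon>0$, depending only on the hexagon, such that each point is within $\varepsilon$ of at most two loci, and these cross if there are two. Around two crossing loci of orders $m,m'$ the cone metric is
$$
 g_E+(m\sinh r_1)^2d\theta_1^2+(m'\sinh r_2)^2d\theta_2^2,\qquad\theta_i\in\RR/2\pi\ZZ .
$$
Here $E$ is a right-angled quadrant in $\HH^{n-2}$, and $r_1,r_2$ are the distances to its two faces. The case of one locus is included by allowing $m'=1$.

For each order $m$ choose a smooth function $\sigma_m$ that equals $\sinh r$ near $0$ and $m\sinh r$ for $r\ge\varepsilon$, with $\sigma_m',\sigma_m''>0$ for $r>0$. Such a function exists because the tangent line to $m\sinh r$ at $\varepsilon/2$ is negative at $0$ and crosses the graph of $\sinh r$ at a point of $(0,\varepsilon/2)$; one smooths the resulting convex interpolation. Let $\sigma_1=\sinh$. Replace the two coefficients above by $f_1=\sigma_m(r_1)$ and $f_2=\sigma_{m'}(r_2)$. This is independent of the choice of angular coordinates, and it defines a smooth metric on $Y_H$.

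The curvature operator of this doubly warped product preserves the splitting
$$
 \Lambda^2TE\ \oplus\ (TE\wedge\partial_{\theta_1})\ \oplus\ (TE\wedge\partial_{\theta_2})\ \oplus\ \RR\,\partial_{\theta_1}\wedge\partial_{\theta_2}.
$$
On the four summands it is given by $-1$, $-\nabla^2f_1/f_1$, $-\nabla^2f_2/f_2$ and $-\langle\nabla f_1,\nabla f_2\rangle/f_1f_2$. In $E$ we have
$$
 \nabla^2r_i=\tanh r_i\,(g_E-dr_i^2),\qquad\langle\nabla r_1,\nabla r_2\rangle=\tanh r_1\tanh r_2 .
$$
Put $\tau_m=\sigma_m'\tanh r/\sigma_m$. The eigenvalues of the curvature operator are then the negatives of
$$
 1,\quad \frac{\sigma_m''}{\sigma_m}(r_1),\quad \tau_m(r_1),\quad \frac{\sigma_{m'}''}{\sigma_{m'}}(r_2),\quad \tau_{m'}(r_2),\quad \tau_m(r_1)\,\tau_{m'}(r_2).
$$
The functions $\sigma_m''/\sigma_m$ and $\tau_m$ are positive and continuous, and they equal $1$ near $0$ and for $r\ge\varepsilon$. They are therefore bounded above and away from zero. Only finitely many orders occur, so the curvature bounds are uniform in $H$. The volume bound holds because $\sigma_m(r)/(m\sinh r)$ is bounded.
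\end{proof}

\section{Concluding the proofs}

\begin{proof}[Proof of Theorem \ref{thm:family}]
The constants are chosen in the following order: the hexagon as in \S\ref{sec:arith}, the orders $m_t$ as in \eqref{eq:orders}, the number $w$ as in Proposition \ref{prop:notQI}, and the lattice $\Gamma$ as in Proposition \ref{prop:lattice}. None of them depends on $H$.

The manifold $M_H$ has volume $4[F:H]\vol(Z)$. Let $Y_H$ be its branched cover from Lemma \ref{lem:cover}, with the metric of Lemma \ref{lem:smooth} rescaled so that $K\ge-1$. This gives (1) and (2). The group $\pi_1(Y_H)$ acts properly and cocompactly on $X_H$, so (3) follows from Proposition \ref{prop:notQI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:growth}]
The number of subgroups of index $d$ in $F$ is the number of transitive triples of permutations of $d$ letters, divided by $(d-1)!$. Taking the first permutation to be a $d$-cycle shows that this is at least $(d!)^2$. With $d=\lfloor v/C\rfloor$, Theorem \ref{thm:family} gives
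$$
 \QI_{n,\lambda}(v)\ge(d!)^2\ge v^{v/C}
$$
for large $v$. Decreasing $\lambda$ only enlarges the class of manifolds. The upper bounds in the corollary follow from Theorem \ref{thm:BGS}.
\end{proof}

\begin{rem}
The loss in the pinching is built into the method. The markers are detected because they contain buildings of conformal dimension greater than $2n+1$, whereas the conformal dimension of the whole boundary is at most $(n-1)/\sqrt\lambda$. It would be interesting to know whether Theorem \ref{thm:main} holds for every $\lambda<1$.
\end{rem}

\end{document}
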